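\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\let\mathcal\mathscr
\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\P{{\bf P}}
\def\cA{\mathcal{A}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cY{\mathcal{Y}}
\def\cZ{\mathcal{Z}}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\isom{\simeq}
\def\moins{\smallsetminus}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}

\begin{document}
\title[The theta divisor of Fano threefolds of degree 10]{On the theta divisor of prime Fano threefolds of degree 10}
\author{Claude}
\date{Autonomous unpublished manuscript}

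\begin{abstract}
We prove a conjecture of Debarre, Iliev, and Manivel on the intermediate Jacobian of a general complex prime Fano threefold of degree 10. The singular locus of its theta divisor has dimension 4, and its only component of that dimension is a translate of the sum of two Fano surfaces. We determine the tangent cones along this component and deduce that these intermediate Jacobians are dense in an irreducible component of the Andreotti--Mayer locus $N_4\subset\cA_{10}$. The proof goes by specialization to Jacobians of plane sextics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent{\bf Singularities of the theta divisor.} Let $X$ be a general complex prime Fano threefold of degree 10, also called a Gushel--Mukai threefold. Its intermediate Jacobian $(J(X),\Theta)$ has dimension 10 and depends on 20 moduli (\cite{dim1}). It contains two distinguished surfaces $F$ and $F^\star$, defined up to translation: the Albanese images of the surfaces of conics on $X$ and on a line transform of $X$. Guided by the nodal case, Debarre, Iliev, and Manivel conjectured the following statement (\cite{dim2}, Conjecture 8.1), which is our main result (Theorem \ref{main}).

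\smallskip
{\em The singular locus of $\Theta$ has dimension $4$. It has exactly one irreducible component $\Sigma$ of that dimension, and $\Sigma$ is a translate of $F+F^\star$.}

\smallskip
\noindent{\bf Tangent cones and the Schottky problem.} One attaches to $X$ a 6-dimensional vector space $V$ and a Lagrangian subspace $A\subset\wedge^3V$, which can be identified with the tangent space to $J(X)$. We show that the tangent cones to $\Theta$ at general points of $\Sigma$ are explicit quadrics of rank 6, and that they span the 35-dimensional space of restrictions to $A$ of the Pl\"ucker equations of $G(3,V)$ (Theorems \ref{cones} and \ref{main}).

This gives the analog of the theorem of Andreotti and Mayer on Jacobians of curves (\cite{am}): {\em the closure of the set of all $J(X)$ is an irreducible component of the locus of principally polarized abelian varieties of dimension $10$ such that $\dim\Sing(\Theta)\ge4$} (Theorem \ref{AM}). As anticipated in \cite{dim2}, the general fiber of the period map can also be read off from $\Sigma$ (Corollary \ref{tor}).

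\smallskip
\noindent{\bf Plane sextics.} We use no parametrization of $\Theta$. Instead, we specialize $J(X)$ to the Jacobian of a smooth plane sextic $C$ (\S\ref{spec}). One of the two surfaces becomes the surface of collinear triples on $C$, and the other becomes $C-C$.

The limit theta divisor is singular in dimension 6, so semicontinuity gives neither the existence nor the uniqueness of $\Sigma$. For existence, we view the theta function as a generator of the kernel of a matrix and bound its order of vanishing {\em from below} by means of the minors of this matrix (\S\ref{exist}). For uniqueness, we show that, away from a threefold, the singular points that survive the deformation are singular points of an explicit divisor in the Brill--Noether locus $W^1_9(C)$ (\S\ref{uniq}).

We do not decide whether $\Sing(\Theta)$ has further components of smaller dimension, nor do we treat the nodal variant (\cite{dim2}, Conjecture 8.2).

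\smallskip
\noindent{\bf Earlier work.} The survey \cite{deb2}, updated in 2025, records that a description of $\Sing(\Theta)$ was lacking. The closest results concern quartic double solids. For those, Voisin constructed a 5-dimensional component of $\Sing(\Theta)$ (\cite{voi}), which Debarre applied to the Torelli problem (\cite{deb1}). The idea of studying $\Theta$ by restricting its translates to a Fano surface comes from \cite{wel} and \cite{voi}, and \S\ref{uniq} is in the spirit of \cite{sv}.

We rely on the description of $J(X)$ by Debarre and Kuznetsov (\cite{dk4}). The Lagrangian to which we specialize occurs in O'Grady's work (\cite{og}), and related specializations of hyperk\"ahler fourfolds with an involution are studied in \cite{fer} and \cite{fmos}.

\section{Notation}

$\bullet$ $V$ is a 6-dimensional complex vector space, with $\wedge^6V=\C$, and $A\subset\wedge^3V$ is Lagrangian for the wedge product. Contraction with $\psi\in V^\vee$ is written $i_\psi$. Projective spaces parametrize lines.

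$\bullet$ For $v\in\P(V)$ and $\phi\in\P(V^\vee)$, we set $\Lambda_v=v\wedge(\wedge^2V)$ and $\Lambda_\phi=\wedge^3\ker(\phi)$, and $K_v=A\cap\Lambda_v$ and $K_\phi=A\cap\Lambda_\phi$. If $Q=T_{\P(V)}(-1)$, the Lagrangians $\Lambda_v$ are the fibers of a vector bundle $\Lambda\isom(\wedge^2Q)(-1)\isom\wedge^3Q^\vee$, with determinant $\cO(-6)$.

$\bullet$ $Y_A=\{v\mid K_v\ne0\}$, \ $Y=\{v\mid\dim K_v\ge2\}$, \ $Y^\star=\{\phi\mid\dim K_\phi\ge2\}$. Replacing $A$ with $A^\perp\subset\wedge^3V^\vee$ exchanges $Y$ and $Y^\star$.

$\bullet$ $S\to Y$ and $S^\star\to Y^\star$ are the double \'etale covers of \S\ref{known}, with involutions $\iota$. On $Y$ and $S$, the sheaf $\cO(1)$ is pulled back from $\P(V)$.

$\bullet$ $E$ is the space of linear forms on $\P^2$, and $C\subset\P^2$ is a very general sextic, with equation $f\in\Sym^6E$ and hyperplane class $H$. It has genus 10, canonical class $3H$, and gonality 5. We have $\End(J(C))=\Z$, because the monodromy group is Zariski dense in the symplectic group (\cite{bea}).

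$\bullet$ $I$ is the kernel of the multiplication $\Sym^2(\Sym^3E)\to\Sym^6E$. It is an irreducible $\SL(E)$-module of dimension 27, and a hyperplane in the space $I_2(C)$ of quadrics containing the canonical model of $C$.

\section{The surfaces $S$ and $S^\star$}

\subsection{Lagrangians and intermediate Jacobians}\label{known}
We say that $A$ is {\em nondegenerate} if it contains no nonzero decomposable vector and all the spaces $K_v$ and $K_\phi$ have dimension $\le2$. This is a dense open condition, which we assume throughout this section. The following facts hold for $A$ and for $A^\perp$.

\begin{itemize}
\item[a)] $Y_A$ is an integral normal sextic, with singular locus $Y$ and projective dual $Y_{A^\perp}$. It determines $A$, and the stabilizer of $A$ in $\PGL(V)$ is finite. With its determinantal scheme structure, $Y$ is a smooth connected surface (O'Grady; see \cite{dk1}, Appendix B).
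\item[b)] $H^1(Y,\cO_Y)=0$ and $H^0(Y,\cO(1))=V^\vee$ (\cite{dk2}, Corollary B.5). If $K$ is the rank-2 bundle on $Y$ with fibers $K_v$, the line bundle $\eta=(\det K)(3)\isom\omega_Y(-3)$ has order 2 and defines a connected double \'etale cover $S\to Y$ (\cite{dk3}, Theorem 5.2). In particular, $Y$ is of general type.
\item[c)] $A$ is the Lagrangian of a smooth prime Fano threefold $X$ of degree 10, and a general $X$ has a general Lagrangian (\cite{dk1}, \S3). There are isomorphisms $\Alb(S)\isom J(X)\isom\Alb(S^\star)$ (\cite{dk4}, Theorem 1.1).
\end{itemize}

The surfaces $S^\star$ and $S$ are the minimal models of the surfaces of conics on $X$ and on its line transforms (\cite{dk4}, \cite{dk5}). We let $F$ and $F^\star$ be the images of $S$ and $S^\star$ in $J(X)$. Since $\iota$ acts by $-1$ on the Albanese varieties, each of them is a translate of its opposite.

\subsection{The quadrics $\mu(v,\psi)$}\label{mu}
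For $v\in V$ and $\psi\in V^\vee$, the formula
$$\mu(v,\psi)(\xi,\xi')=v\wedge i_\psi\xi\wedge\xi'$$
defines a symmetric bilinear form on $A$. The linear map $\mu:\End(V)\to\Sym^2A^\vee$ is the infinitesimal action on the Lagrangian Grassmannian. By a), its kernel consists of the scalars, so {\em its image has dimension $35$}. This image is the space of restrictions of the Pl\"ucker equations of $G(3,V)$.

Let $u:\Lambda\to A^\vee\otimes\cO$ be the map given by the wedge product. Its determinant is an equation of $Y_A$, and both $u$ and its transpose have kernel $K_v$ at $v$.

\begin{lemm}\label{lift}
Any section $\sigma$ of $A^\vee\otimes\cO_{\P(V)}(1)$ such that $\sigma(v)$ vanishes on $K_v$ for all $v\in Y$ is the image under $u$ of a section of $\Lambda(1)$. Moreover, the spaces $K_v$, for $v\in Y$, span $A$.
\end{lemm}

\begin{proof}
Set $\widehat Y=\{(v,\xi)\in\P(V)\times\P(A)\mid\xi\in K_v\}$, with hyperplane classes $h$ and $h_A$. Near a point of $Y$, the sextic is the determinant of a symmetric $2\times2$ matrix whose entries are part of a coordinate system. Hence $\widehat Y$ is smooth and is the blow-up of $Y_A$ along $Y$, with an exceptional divisor $e$ of degree $-2$ on its fibers. The Gauss map is a birational morphism $\widehat Y\to Y_{A^\perp}$ given by $h'=5h-e$. Thus $h$ and $h'$ are nef, and $h^4=h'^4=6$.

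Away from $e$, the kernel and the cokernel of $u$ are dual line bundles, so that $2h_A=6h$ there. Taking degrees on the fibers of $e$, we get $2h_A=6h-e$.

Now $\sigma$ induces a section of $h+h_A-e$. If it were nonzero, the class $2(h+h_A-e)=3h'-7h$ would be effective, and we would have $(3h')^4\ge(7h)^4$, which is false. So $\sigma(v)$ vanishes on $K_v$ for all $v\in Y_A$. The cokernel of $u$ is a Cohen--Macaulay, hence torsion-free, sheaf on $Y_A$. The image of $\sigma$ in it is therefore zero.

If $\lambda\in A^\vee$ vanishes on $K_v$ for all $v\in Y$, we apply this to the product of $\lambda$ with a linear form. We find that $\lambda$ maps to zero in the cokernel of $u$, hence comes from $H^0(\Lambda)=0$.
\end{proof}

\begin{prop}\label{rigid}
Let $q:V\to\Sym^2A^\vee$ be a linear map such that $K_v\subset\ker q(v)$ for all $v\in Y$. There exists $\psi\in V^\vee$ such that $q=\mu(\cdot,\psi)$.
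\end{prop}

\begin{proof}
By Lemma \ref{lift}, we have $q=u\beta$, with $\beta:A\otimes\cO\to\Lambda(1)$. For $v\in Y_A\moins Y$, the image of $q(v)$ is orthogonal to $K_v$. By symmetry, $q(v)$ kills $K_v$, so that $\beta$ maps the line $K_v$ into itself. This defines a section of $\cO(1)$ on $Y_A\moins Y$, which by normality is a linear form $\psi$.

For $\mu(\cdot,\psi)$, the map $\beta$ is $\xi\mapsto v\wedge i_\psi\xi$, and it acts on $K_v$ by $\psi(v)$. After subtracting $\mu(\cdot,\psi)$, we may therefore assume that $\beta$ kills $K_v$ along $Y_A\moins Y$. Then $\beta=r\circ{}^tu$, where $r:\Lambda^\vee\to\Lambda(1)$ is regular outside $Y$, hence everywhere. Since $q=u\circ r\circ{}^tu$, the map $r$ is symmetric. But $\Sym^2\Lambda$ is the sum of the Schur powers of $Q^\vee$ of types $(2,2,2)$ and $(2,1,1,1,1)$, so that $H^0((\Sym^2\Lambda)(1))=0$ by the Borel--Weil theorem. Hence $r=0$.
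\end{proof}

\subsection{The tangent bundle of $S$}
The following is a form of Logachev's tangent bundle theorem (\cite{lo}, Theorem 4.14); compare also \cite{dk4}, Proposition 2.5.

\begin{prop}\label{tangent}
The tangent space to $\Alb(S)$ can be identified with $A$ in such a way that, at each point of $S$ over $v\in Y$, the differential of the Albanese map has image $K_v$.
\end{prop}

\begin{proof}
On $Y$, we have $K(1)\subset\wedge^2Q$ and $\wedge^4Q=Q^\vee(1)$. The formula $w\otimes w'w''\mapsto i_{w'\wedge w''}w$ defines a map
$$(K\otimes\Sym^2K)(3)\to Q(1)=T_{\P(V)}.$$
It vanishes on $(\Sym^3K)(3)$, because $i_{w\wedge w}w=0$, hence factors through $K\otimes\eta$.

Each $K_v$ is a pencil of bivectors of constant rank 4. In a suitable basis of $V/v$, it is spanned by $e_1\wedge e_4+e_2\wedge e_5$ and $e_1\wedge e_5+e_3\wedge e_4$ (see \cite{dim2}, \S9.1). The linear forms $w'\wedge w''$, which are the equations of $T_{Y,v}$, span $\langle e_1^*,e_2^*,e_3^*\rangle$, and the image of our map is $\langle e_4,e_5\rangle$. Hence $T_Y\isom K\otimes\eta$, and $T_S$ is the pull-back of $K$. The resulting map $A^\vee\to H^0(S,\Omega^1_S)$ is injective by Lemma \ref{lift}, hence bijective by c).
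\end{proof}

\subsection{The curves $\Gamma_{s^\star}$}
Over the hyperplane section of $Y$ defined by a point of $Y^\star$, the cover $S\to Y$ splits (\cite{dk4}). We need this splitting in families.

\begin{prop}\label{split}
The divisor with equation $\phi(v)=0$ in $S\times S^\star$ can be written as $\Gamma+\Gamma'$, where $\Gamma'=(\iota\times1)\Gamma=(1\times\iota)\Gamma$. The unordered pair $\{\Gamma,\Gamma'\}$ depends algebraically on $A$.
\end{prop}

\begin{proof}
Let $U\subset Y\times Y^\star$ be defined by $\phi(v)=0$ and $K_v\cap K_\phi=0$. We first check that $U$ is dense in the divisor $\phi(v)=0$. A nonzero vector of $A$, being indecomposable, lies in at most one $K_v$ and in at most one $K_\phi$. If $U$ were not dense, the irreducible threefolds $\bigcup_{v\in Y}\P(K_v)$ and $\bigcup_{\phi\in Y^\star}\P(K_\phi)$ would therefore be equal. We never have $K_v=K_\phi$, because a pencil in $\Lambda_v\cap\Lambda_\phi=v\wedge(\wedge^2\ker\phi)$ contains decomposable vectors. The lines $\P(K_\phi)$ would then map to rational curves covering $Y$, which contradicts b).

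We now work over $U$ and set $B=\Lambda_v\cap\Lambda_\phi$. This bundle has rank 6 and determinant $\cO(-3,-3)$, and $A\cap B^\perp=K_v\oplus K_\phi$. Consider the following perfect pairings, induced by the wedge product, and their determinants:
$$\begin{array}{llll}
\delta:&A/K_v\times\Lambda_v/K_v,&\delta':&A/K_\phi\times\Lambda_\phi/K_\phi,\\
a:&K_\phi\times\Lambda_v/(B\oplus K_v),\quad&a':&K_v\times\Lambda_\phi/(B\oplus K_\phi),\\
\delta_0:&A/(K_v\oplus K_\phi)\times B,&c:&\Lambda_v/B\times\Lambda_\phi/B.
\end{array}$$
Computing by blocks, we find $\delta=\pm\delta_0a$, $\delta'=\pm\delta_0a'$, and $c=\pm aa'$. Hence $\delta/\delta'=\pm a^2/c$.

Here $\delta$ and $\delta'$ are the trivializations of the squares of $\eta$ and of its analog $\eta^\star$ that define $S$ and $S^\star$, and $a$ is an isomorphism between $\eta$ and $\eta^\star$. As for $c$, it is a section of the trivial line bundle on the whole flag variety $\{\phi(v)=0\}$, hence a constant. The two double covers of $U$ are thus isomorphic, by an isomorphism which is canonical up to $\iota$. Its graph and the conjugate graph partition the inverse image of $U$ in $S\times S^\star$. They give $\Gamma$ and $\Gamma'$.
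\end{proof}

For $s^\star\in S^\star$ over $\phi$, the fiber $\Gamma_{s^\star}$ is a curve in $S$. Since $S^\star$ is connected, we have
\begin{equation}\label{half}
\Gamma_{s^\star}+\iota\Gamma_{s^\star}={\rm div}(\phi)\qquad{\rm and}\qquad\Gamma_{s^\star}\equiv_{\rm num}\iota\Gamma_{s^\star}.
\end{equation}

\section{Specialization to a plane sextic}\label{spec}

\subsection{The Lagrangians $A_t$}\label{At}
Take $V=\Sym^2E$. The $\SL(E)$-module $\wedge^3V$ is the sum of two dual Lagrangians, $A_0=\Sym^3E^\vee$ and $\Sym^3E$. For $r\in E^\vee$, the vector $r^3\in A_0$ spans $\wedge^3\Sym^2(r^\perp)$. The sextic $f$ defines a symmetric form $\kappa_f(\xi,\xi')=\langle f,\xi\xi'\rangle$ on $A_0$, normalized by $\kappa_f(r^3,r^3)=f(r)$. We let $A_t$ be the graph of $t\kappa_f$, for $t$ in a disk $\Delta$ around 0 which we shrink as needed.

The tangent space at $A_0$ to the Lagrangian Grassmannian is $\Sym^6E\oplus I$. The tangent space to the $\SL(V)$-orbit of $A_0$ is a nonzero quotient of the irreducible 27-dimensional module $\mathfrak{sl}(V)/\mathfrak{sl}(E)$, hence is $I$. It follows that, when $f$ and $t$ vary, {\em the $\SL(V)$-orbits of the $A_t$ are Zariski dense in the Lagrangian Grassmannian}. In particular, $A_t$ is nondegenerate for $t\ne0$. We write $Y_t$, $S_t$, etc., for the associated surfaces.

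Recall that the intersection of two varying Lagrangians is locally the kernel of a symmetric matrix $M$ that vanishes at the base point. The differential of $M$ there is the difference of the quadratic forms that represent the derivatives of the two Lagrangians, restricted to their intersection. The following lemma is proved in \S\ref{app1}.

\begin{lemm}\label{A0}
{\rm a)} For $\ell\in\P(E)$, we have $A_0\cap\Lambda_{\ell^2}=\Sym^3(E/\ell)^\vee$. The derivative of $\Lambda_v$ identifies the normal space at $\ell^2$ to the Veronese surface with the kernel of the multiplication $\Sym^2(\Sym^3(E/\ell))\to\Sym^6(E/\ell)$.

{\rm b)} For distinct points $p$ and $q$ of $\P^2$, we have $A_0\cap\Lambda_{pq}=\langle p^3,q^3\rangle$. The derivative of $\Lambda_\phi$ in a direction normal to the discriminant cubic of $\P(V^\vee)$ is a nonzero form for which $p^3$ and $q^3$ are isotropic.
\end{lemm}

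\subsection{The surface $S_0$}
Let $S_0\subset C^{(3)}$ be the scheme of collinear divisors $D$, defined by the determinant of the evaluation $E\to H^0(\cO_D(H))$. When $f$ varies, these schemes form a vector bundle over the smooth variety of collinear subschemes of length 3 of $\P^2$. Hence $S_0$ is a smooth surface. Residuation in a line is an involution $\iota$ of $S_0$, which has no fixed points since $C$ has no tritangents.

\begin{prop}\label{family}
The surfaces $S_t$, for $t\in\Delta$, form a smooth projective family $\cS\to\Delta$, with an involution $\iota$ and a morphism to $\P(V)$. On $S_0$, this morphism sends a divisor contained in a line $\ell$ to $\ell^2$.
\end{prop}

\begin{proof}
Consider the deformation of $\P(V)$ to the normal bundle of the Veronese surface, with parameter $t$, and let $\cY$ be the closure of $\bigcup_{t\ne0}Y_t$ in its total space. By Lemma \ref{A0}.a), the $4\times4$ matrix $M(v,t)$ becomes divisible by $t$ on this space. For $t=0$, the matrix $M/t$ identifies, up to sign, the normal space at $\ell^2$ with the affine space of elements of $\Sym^2(\Sym^3(E/\ell))$ that map to $f|_\ell$.

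None of these elements has rank $\le1$, and those of rank 2 are the factorizations of $f|_\ell$ into two cubics. The locus where $M/t$ has rank $\le2$ therefore has codimension at most 3, and its central fiber is the smooth surface $Y_0=S_0/\iota$. Near $Y_0$, it is consequently smooth over $\Delta$ and equal to $\cY$. Since $Y_0$ is compact and the $Y_t$ are connected, $\cY\to\Delta$ is smooth and proper. Its map to $\P(V)\times\Delta$ is finite.

The kernel of $M/t$ extends $K$, hence $\eta$, to $\cY$. The order of a torsion line bundle is constant in a smooth proper family, so $\eta|_{Y_0}$ has order 2. At the point $f|_\ell=cc'$, the fiber of $K$ is the annihilator of the pencil $\langle c,c'\rangle\subset\Sym^3(E/\ell)$. On $S_0$, the determinant of this pencil is trivialized by $c\wedge c'$, and $\det\Sym^3(E/\ell)=\cO_{\P(E)}(6)=\cO(3)$. So $\eta$ becomes trivial on $S_0$, and the double cover of $\cY$ defined by $\eta$ has central fiber $S_0$.
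\end{proof}

Let $C^\circ\subset C$ be the set of points that lie on no flex line and on no bitangent. The projection from $p\in C^\circ$ is a simply branched cover $C\to\P^1$ of degree 5, hence has monodromy group $\mathfrak S_5$. The curve
$$C_p=\{D\in S_0\mid p\in D\}$$
is therefore integral, and $C_p+\iota C_p$ is the inverse image of the pencil of lines through $p$. Counting on a general line, we get
\begin{equation}\label{numbers}
C_p\cdot C_q=4\qquad{\rm and}\qquad C_p\cdot\iota C_q=6.
\end{equation}

\subsection{The abelian varieties $J_t$}\label{Jt}

\begin{lemm}
The natural map $\Alb(S_0)\to J(C)$ is an isomorphism.
\end{lemm}

\begin{proof}
Both sides have dimension 10, by Proposition \ref{family}, so it suffices to prove surjectivity on integral $H_1$. Project from $p\in C^\circ$. By the L\"uroth--Clebsch normal form, there is a disk in $\P^1$ whose inverse image consists of a double cover $C'$ of genus 10 and of three disks. For $r\in C'$, let $r'$ be the point of the first disk in the same fiber. The map $C'\to S_0$, $r\mapsto p+r+r'$, followed by the map to $J(C)$, induces the natural surjection $H_1(C',\Z)\to H_1(C,\Z)$.
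\end{proof}

Choose a section of $\cS\to\Delta$ and let $\alpha:\cS\to\cJ$ be the relative Albanese map. The family $\cJ\to\Delta$ is polarized and $\End(J_0)=\Z$, so the principal polarization of $J_0=J(C)$ extends to $\cJ$. We choose a family of theta divisors $\Theta_t$, with equation $\theta$, and identify $(J_0,\Theta_0)$ with $(\Pic^9(C),W_9)$.

For very general $t$, we have $\End(J_t)=\Z$. By \S\ref{known}.c), $(J_t,\Theta_t)$ is then the intermediate Jacobian of the threefolds with Lagrangian $A_t$, and $\alpha(S_t)$ is a translate of $F$. The assertions of Theorems \ref{cones} and \ref{main} are constructible conditions. By \S\ref{At}, {\em it suffices to prove them for these $J_t$}.

\subsection{The limit of $S^\star$}
Set $S_0^\star=\{(p,q)\in C^\circ\times C^\circ\mid p\ne q\}$.

\begin{prop}\label{dual}
There is a submersion $\cS^\star\to\Delta$ with central fiber $S_0^\star$, whose fiber at $t\ne0$ is an open subset of $S_t^\star$, such that the curves $\Gamma_{s^\star}$ extend to a flat family over $\cS^\star$, with $\Gamma_{(p,q)}=C_q+\iota C_p$.
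\end{prop}

\begin{proof}
Deform $\P(V^\vee)$ to the normal bundle of the smooth part of the discriminant cubic. By Lemma \ref{A0}.b), the matrix $M/t$ is, for $t=0$ and up to sign,
$$\begin{pmatrix}f(p)&n\\n&f(q)\end{pmatrix},$$
where $n$ is an affine coordinate on the normal line at $pq$. Its entries vanish transversally. We obtain a submersion $\cY^\star\to\Delta$ whose fiber at $t\ne0$ is open in $Y_t^\star$, and whose central fiber is the set of $\phi=pq$, with $(p,q)\in S_0^\star$.

In the relative Hilbert scheme of $\cS$, pulled back to $\cY^\star$, the effective divisors that satisfy (\ref{half}) form an analytic space which is finite over $\cY^\star$. The closure $\cS^\star$ of the set of curves $\Gamma_{s^\star}$, for $t\ne0$, is a union of components of this space. It is stable under $\iota$ and has degree at most 2 over $\cY^\star$.

On $S_0$, we have ${\rm div}(pq)=C_p+\iota C_p+C_q+\iota C_q$. By (\ref{numbers}), $C_p+C_q$ is not numerically equivalent to its conjugate. The only solutions of (\ref{half}) are therefore $C_q+\iota C_p$ and its conjugate $C_p+\iota C_q$. Both belong to $\cS^\star$. It follows that $\cS^\star\to\cY^\star$ is a double \'etale cover near the central fiber, and we shrink $\cY^\star$ accordingly.
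\end{proof}

\section{The fourfold $\Sigma$}\label{exist}

\subsection{Restricting translates of $\Theta$ to $S$}\label{rest}
For $b\in J_t$, let $L_b$ be the pull-back of $\cO(\Theta_t)$ by $s\mapsto\alpha(s)+b$. The map $b\mapsto L_b$ identifies $\cJ$ with a component of the relative Picard scheme of $\cS$.

For a line bundle $P$ on $C$, let $T_P$ and $N_P$ be the line bundles on $C^{(3)}$ whose local sections are the symmetric and the antisymmetric sections of $P^{\boxtimes3}$. The fiber of $N_P$ at $D$ is $\det H^0(P|_D)$, and $\cO(S_0)=N_H$. We have an exact sequence
\begin{equation}\label{seq}
0\to T_{P-H}\to N_P\to N_P|_{S_0}\to0.
\end{equation}
When $\deg(P)=12$, the bundle $N_P$ is the pull-back of $\cO(\Theta_0)$ by $D\mapsto3H-P+D$.

If $D$ lies on the line $\ell$, we have $H^0(\cO_D(2H))=\Sym^2(E/\ell)$, so that $N_{2H}|_{S_0}=\cO_{\P(E)}(3)=\cO(1)(C_p+\iota C_p)$. For $(p,q)\in S_0^\star$, we get
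\begin{equation}\label{bundle}
N_{2H+q-p}|_{S_0}\isom\cO(1)(C_q+\iota C_p).
\end{equation}
We can therefore define a holomorphic map $b:\cS^\star\to\cJ$ and, for $t\ne0$, morphisms $b:S_t^\star\to J_t$, by
$$L_{b(s^\star)}\isom\cO(1)(\Gamma_{s^\star}).$$
For $t=0$, we have $\alpha(D)+b(p,q)=H-q+p+D$.

Loops in $S_0^\star$ deform to the nearby fibers, and their images by $(p,q)\mapsto p-q$ generate $H_1(J_0,\Z)$. Hence $b$ induces an isomorphism $\Alb(S_t^\star)\to J_t$. For very general $t$, the irreducible variety
$$\Sigma_t=\alpha(S_t)+b(S_t^\star)$$
is thus a translate of $F+F^\star$. We also set
$$\Sigma_0=\{H-q+p+D\mid p,q\in C,\ D\in S_0\}\subset\Sing(\Theta_0).$$
When $p\ne q$ and $D$ is general, the conics through $p+D$ form a pencil, so that $h^0(H-q+p+D)=2$ by Riemann--Roch. The moving and fixed parts of this linear system determine $q$, $p$, and $D$. Hence $\Sigma_0$ has dimension 4, and so does $\Sigma_t$.

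\subsection{Cohomology on $S_0$}
Let $L$ be the line bundle (\ref{bundle}) and set $T=H^1(S_0,\cO)=H^1(C,\cO)$. The following lemma is proved in \S\ref{app2}.

\begin{lemm}\label{cup}
{\rm a)} We have $h^0(S_0,L)=6$.

{\rm b)} For general $\xi\in T$, the cup product with $\xi$ has rank at least $4$ on $H^0(S_0,L)$. It has rank $2$ on $H^0(C,2H+q-p)$ and on $H^0(C,H+q-p)$.

{\rm c)} There is a nonzero $\sigma_0\in H^0(S_0,L)$ such that any linear map $\sigma:T\to H^0(S_0,L)$ that satisfies $\sigma(\xi)\cup\xi=0$ for all $\xi$ takes its values in $\C\sigma_0$.
\end{lemm}

\begin{lemm}\label{torsion}
Let $L_\eps$ be a deformation of $L$ over $R=\C[[\eps]]$ in a general direction $\xi\in T$. Then $H^0(L_\eps)$ has rank $1$ and $H^1(L_\eps)$ is killed by $\eps^2$.
\end{lemm}

\begin{proof}
Write $L_\eps=N_{P_\eps}|_{S_0}$, where $P_\eps$ is a deformation of $P=2H+q-p$. The pair $(h^0,h^1)$ is $(5,2)$ for $P$ and $(2,5)$ for $P-H$. Let $\mathcal K$ be the complex $R\stackrel{\eps}{\to}R$, in degrees 0 and 1. Lemma \ref{cup}.b) gives
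$${\bf R}\Gamma(P_\eps)\isom R^{\oplus3}\oplus\mathcal K^{\oplus2}\qquad{\rm and}\qquad{\bf R}\Gamma(P_\eps-H)\isom R^{\oplus3}[-1]\oplus\mathcal K^{\oplus2}.$$
By the K\"unneth formula, the torsion in the cohomology of $N_{P_\eps}$ and of $T_{P_\eps-H}$ is killed by $\eps$. Modulo torsion, this cohomology has rank 1, and is in degree 0 for the former and in degree 3 for the latter. The lemma now follows from (\ref{seq}).
\end{proof}

\subsection{The order of vanishing of the theta function}

\begin{prop}\label{sing}
For small $t\ne0$, the divisor $\Theta_t$ is singular along $\Sigma_t$.
\end{prop}

\begin{proof}
Take a germ of section of $\cS^\star\to\Delta$ through a point $(p,q)$, and let $b(t)$ be its image in $\cJ$. It suffices to prove that $\Theta_t$ is singular along $\alpha(S_t)+b(t)$. Indeed, this closed analytic condition will then hold on a neighborhood of $S_0^\star$ in $\cS^\star$, hence on the whole irreducible surface $S_t^\star$.

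Write the points of $\cJ$ near $b(0)$ as $b(t)+z$, with $z=(z_1,\dots,z_{10})$, and set $\cO=\C\{t,z\}$. The cohomology of the family $L_{b(t)+z}$ is computed, compatibly with base change, by a minimal complex of free $\cO$-modules. By Lemma \ref{cup}.a), its first differential is a matrix
$$d:\cO^6\to\cO^{h^1(L)}.$$
For $t=0$, the part of $d$ which is linear in $z$ is the cup product (\cite{gl}, \S1). Since $H^0(L_{b(t)})$ contains $H^0(Y_t,\cO(1))=V^\vee$, {\em the entries of $d$ are in the ideal $(z)$}.

The function $\theta(\alpha(s)+b(t)+z)$ is a section of our family of line bundles. It defines a vector $\vartheta\in\cO^6$ such that $d\vartheta=0$. Since $\Theta_0$ is singular along $\Sigma_0$, the vector $\vartheta(0,z)$ vanishes to order at least 2 at $z=0$.

Moreover, the entries of $\vartheta$ have no common factor. Otherwise, there would be an irreducible divisor $B\subset J_0$ such that $B+\alpha(S_0)\subset\Theta_0$. We would have $B+\alpha(s)=\Theta_0$ for all $s\in S_0$, which is impossible because no nonzero translation preserves $\Theta_0$.

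\smallskip
{\em Step 1: $\vartheta$ vanishes modulo $(z)$.} Restrict $d$ to a general line $t=0$, $z=\eps\xi$. By Lemma \ref{torsion}, it has rank 5, and each of its elementary divisors is $\eps$ or $\eps^2$. By Lemma \ref{cup}.b), at least four of them are $\eps$. Some $5\times5$ minor of $d(0,z)$ therefore has order at most 6 at $z=0$.

Take the five rows of this minor and let $m\in\cO^6$ be the vector of their signed maximal minors. Over the fraction field, the kernel of these rows is the line spanned by $m$, and it contains $\vartheta$. Since $\cO$ is factorial and the entries of $\vartheta$ are coprime, we have
$$m=g\,\vartheta,\qquad{\rm with}\quad g\in\cO.$$
The order of $g(0,z)$ is at most $6-2=4$, so $g\notin(z)^5$. But all the entries of $m$ are in $(z)^5$. As the $(z)$-adic order is a valuation, the entries of $\vartheta$ are in $(z)$. This means that $\alpha(S_t)+b(t)\subset\Theta_t$.

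\smallskip
{\em Step 2: $\vartheta$ vanishes modulo $(z)^2$.} Assume that the part of $\vartheta$ which is linear in $z$ is nonzero. Write it as $t^k\sigma(t,z)$, with $\sigma(0,\cdot)\ne0$. Take the terms of degree 2 in $z$ in the equation $d\vartheta=0$, divide by $t^k$, and set $t=0$. We obtain $\sigma(0,\xi)\cup\xi=0$ for all $\xi$. By Lemma \ref{cup}.c), we have $\sigma(0,\xi)=\lambda(\xi)\sigma_0$, where $\lambda$ is a nonzero linear form.

By Step 1, the derivative of $\theta$ along $\alpha(S_t)+b(t)$ is zero. So, for $t\ne0$ and any tangent vector $w$ to $S_t$ at a point $s$, the section $\sigma(t,\alpha_*w)$ of $L_{b(t)}$ vanishes at $s$. By continuity, this also holds for $t=0$. The 1-form $\alpha^*\lambda$ on $S_0$ then vanishes wherever $\sigma_0$ does not, hence everywhere. Thus $\lambda=0$, a contradiction.
\end{proof}

\subsection{The tangent cones}

\begin{theo}\label{cones}
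Let $X$ be a general prime Fano threefold of degree $10$. The theta divisor of $J(X)$ has multiplicity $2$ at a general point of a translate $\Sigma$ of $F+F^\star$. Under the identification of Proposition \ref{tangent}, the closure of the set of its tangent cones at the double points on $\Sigma$ is
$$\{\mu(v,\psi)\mid v\in Y,\ \psi\in Y^\star\}\subset\P(\Sym^2A^\vee).$$
These quadrics span a vector space of dimension $35$.
\end{theo}

\begin{proof}
We work on $J_t$, with $\Sigma=\Sigma_t$. By semicontinuity, a general point of $\Sigma_t$ is a double point of $\Theta_t$ and, for general $s^\star$, we have $h^0(L_{b(s^\star)})=6$. Every section of $L_{b(s^\star)}$ is then the product of a linear form and the equation of $\Gamma_{s^\star}$.

By Proposition \ref{sing}, the second derivatives of $\theta$ along $\alpha(S_t)+b(s^\star)$ are such sections. There is thus a nonzero linear map $q:V\to\Sym^2A^\vee$ such that the tangent cone at $\alpha(s)+b(s^\star)$ is $q(v)$, for general $s$ over $v$. The kernel of $q(v)$ contains the vectors tangent to $\Sigma_t$, hence both $K_v$ and the tangent plane $\Pi$ to $b(S_t^\star)$ at $b(s^\star)$. By Proposition \ref{rigid}, we have $q=\mu(\cdot,\psi)$ for some nonzero $\psi$, which depends on $s^\star$.

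Let $\xi\in\Pi$. Since $Y$ spans $\P(V)$, the vector $\xi$ is in the kernel of $\mu(v,\psi)$ for all $v\in V$. This means that $v\wedge i_\psi\xi\in K_v$. As $K_v=0$ for general $v$, we get $i_\psi\xi=0$. Hence $\Pi=K_\psi$ and $\psi\in Y^\star$.

The Gauss map $s^\star\mapsto\Pi$ is generically finite, because this holds for $t=0$, where it sends $(p,q)$ to a secant line of the canonical curve. So $\psi$ is a general point of $Y^\star$. The last assertion follows from \S\ref{mu}, since $Y$ and $Y^\star$ span their ambient spaces.
\end{proof}

\section{The singular locus of the theta divisor}\label{uniq}

\subsection{Double points of rank 4 on $\Theta_0$}
We use standard results from \cite{acgh}, Chapters IV--VII. The singular locus $W=W^1_9(C)$ of $\Theta_0$ has pure dimension 6 and class $[\Theta_0]^4/12$. If $h^0(P)=2$, and $(s_i)$ and $(s'_j)$ are bases of $H^0(P)$ and $H^0(3H-P)$, the tangent cone at $P$ is $Q_P=\det(s_is'_j)\in I_2(C)$. Let $W^\circ\subset W$ be the smooth open set where $h^0(P)=2$ and the four products $s_is'_j$ are independent, that is, where $Q_P$ has rank 4.

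\begin{lemm}\label{bad}
We have $\dim(W\moins W^\circ)\le3$.
\end{lemm}

\begin{proof}
Since $C$ has gonality 5, the Martens--Mumford theorem gives $\dim W^1_8\le4$. Consider the map $W^2_9\times C\to W^1_8$, $(P,r)\mapsto P'=P-r$, on the dense set where $r$ is not a base point of $|P|$. It has finite fibers, because $r$ is then a base point of $|3H-P'|$. Hence $\dim W^2_9\le3$.

Assume that $h^0(P)=2$ and that the products are dependent. By the base-point-free pencil trick, we have $P=G+B$ and $3H-P=G+B'$, where $|G|$ is a base-point-free pencil and $B$ and $B'$ are effective. Since $2P=3H+B-B'$, those $P$ for which $\deg(G)\ge8$ form a set of dimension at most 2.

If $\deg(G)\le7$, a general member of $|G|$ contains five collinear points, because it fails to impose independent conditions on cubics (\cite{egh}, Proposition 1). So $G=H-q$ for some $q\in C$. Then $B+B'$ belongs to $|H+2q|=|H|+2q$, so $B$ or $B'$ contains $q$. This gives $h^0(P)\ge3$, a contradiction.
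\end{proof}

Consider the two subvarieties of $W$
$$Z=\{H-q+B\mid q\in C,\ B\in C^{(4)}\}\qquad{\rm and}\qquad Z'=3H-Z.$$
Let $\nu$ be a linear form on $I_2(C)$ with kernel $I$. Applying $\nu$ to the Hessian of $\theta$, we obtain a section $\gamma$ of $\cO_W(\Theta_0)$, given on $W^\circ$ by $\gamma(P)=\nu(Q_P)$.

\begin{prop}\label{gamma}
On $W^\circ$, the divisor of $\gamma$ is $Z+Z'$. It is smooth outside $\Sigma_0$, and has two smooth transverse branches at a general point of $\Sigma_0$.
\end{prop}

\begin{proof}
We have $\gamma(P)=0$ if and only if the matrix of plane cubics $(s_is'_j)$ has determinant zero as a polynomial. It then factors as $(c\,a_ia'_j)$, where $(a_1,a_2)$ and $(a'_1,a'_2)$ are pairs of coprime forms of positive degrees. One of these degrees is 1. The moving part of $|P|$ or of $|3H-P|$ is therefore cut out by the lines through a point, which lies on $C$ since $h^0(P)=2$. So $P\in Z\cup Z'$. The converse is clear, because $|2H+q|$ is cut out by conics.

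The map $C\times C^{(4)}\to Z$ is injective over $W^\circ$, since $B$ is the fixed part of $|P|$. It is also an immersion there. Otherwise, $q+B$ would impose dependent conditions on cubics, hence be collinear, and we would have $h^0(3H-P)\ge3$. So $Z\cap W^\circ$ and $Z'\cap W^\circ$ are smooth of dimension 5, and
$$[Z]=[Z']=[C]*[W_4]=5\,[\Theta_0]^5/5!.$$
Since $[\Theta_0]\cdot[W]=10\,[\Theta_0]^5/5!$, the section $\gamma$ vanishes to order 1 along $Z$ and along $Z'$, provided these varieties are distinct. This follows from the next computation.

Let $P\in Z\cap Z'\cap W^\circ$, with $P=H-q+B$ and $3H-P=H-p+B'$. Then $B+B'$ belongs to $|H+p+q|=|H|+p+q$. As $h^0(P)=2$, we have $q\notin B$ and $p\notin B'$. Hence $B=p+D$ and $B'=q+\iota D$, with $D\in S_0$, and $P\in\Sigma_0$.

Conversely, a general point of $\Sigma_0$ is of this form. The conormal spaces to $Z$ and $Z'$ in $J_0$ at this point are the 5-dimensional spaces of cubics through $p+q+D$ and through $p+q+\iota D$. A cubic in both is the union of the line containing $D$ and a conic through $p$ and $q$. Their intersection thus has dimension 4, so they are distinct.
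\end{proof}

\subsection{The singular points that deform}

\begin{theo}\label{main}
Let $X$ be a general prime Fano threefold of degree $10$. The singular locus of the theta divisor $\Theta$ of $J(X)$ has dimension $4$. Its only irreducible component of that dimension is the translate $\Sigma$ of $F+F^\star$. The tangent cone to $\Theta$ at a general point of $\Sigma$ is a quadric of rank $6$.
\end{theo}

\begin{proof}
Let $\tau(t)$ be the period matrix of $J_t$, and take for $\theta$ the Riemann theta function. Near $\tau(0)$, the period matrices of the deformations of $C$ form a submanifold of the Siegel space, with conormal space $I_2(C)$. Choose coordinates $(m,n)$ in which its equations are $n=0$.

The arc $\tau(t)$ is not contained in this submanifold. Indeed, the tangent cones at double points span a space of dimension at most 28 for a nonhyperelliptic Jacobian of dimension 10, and at least 35 for $J_t$ (Theorem \ref{cones}). We can therefore write
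$$\tau(t)=(m(t),t^kn(t)),$$
where $k\ge1$ and $n(0)$ defines a nonzero linear form $\nu'$ on $I_2(C)$.

\smallskip
{\em Step 1: a local equation.} Near a point of $W^\circ$, the Morse lemma with parameters gives coordinates $(x,y)\in\C^4\times\C^6$ on the fibers of the universal abelian variety such that
$$\theta=x_1^2+\dots+x_4^2+g(y,m,n).$$
For $n=0$, the relative Brill--Noether locus $W^1_9$ has codimension at most 4 and is contained in $\{x=0\}$, hence equal to it. So $g(y,m,0)=0$, and the equation of $\Theta_t$ is
\begin{equation}\label{morse}
x_1^2+\dots+x_4^2+t^kG(y,t)=0.
\end{equation}
The $y_i$ are coordinates on $W^\circ$. By the heat equation, $G(y,0)$ is, up to a unit, the function $P\mapsto\nu'(Q_P)$. For $t\ne0$, the singular locus of $\Theta_t$ is defined by $x=0$ and $G=\partial G/\partial y_i=0$. Hence {\em a point of $W^\circ$ which is a limit of singular points of the $\Theta_t$ is a zero of $G(y,0)$ and of its differential}.

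\smallskip
{\em Step 2: the kernel of $\nu'$ is $I$.} By Proposition \ref{sing}, a general point $P=H-q+p+D$ of $\Sigma_0$ is such a limit, so $\nu'(Q_P)=0$. We have $Q_P=\det(\ell\,l_il'_j)\in I$, where $\ell$ is the line containing $D$, and $(l_i)$ and $(l'_j)$ are bases of the spaces of linear forms vanishing at $q$ and at $p$. This expression is linear in $q=l_1\wedge l_2$ and in $p=l'_1\wedge l'_2$. Since $C$ spans $\P^2$, the span of these quadrics does not change if $p$, $q$, and $\ell$ are allowed to be arbitrary. It is therefore a nonzero $\SL(E)$-submodule of $I$, hence is $I$. Thus $G(y,0)$ is a local equation of the divisor of Proposition \ref{gamma}.

\smallskip
{\em Step 3: conclusion.} Consider the irreducible components of the relative singular locus $\bigcup_t\Sing(\Theta_t)$ that dominate $\Delta$. After a finite base change, which preserves the form of (\ref{morse}), we may assume that their general fibers are irreducible. Let $\cZ$ be one of them, of dimension at least 5. By Proposition \ref{sing}, there is at least one.

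The central fiber $\cZ_0$ is nonempty by properness, of pure dimension $\dim(\cZ)-1\ge4$. By Steps 1 and 2 and Proposition \ref{gamma}, it is contained in $\Sigma_0\cup(W\moins W^\circ)$. Lemma \ref{bad} then gives $\cZ_0=\Sigma_0$ and $\dim(\cZ)=5$.

At a general point of $\Sigma_0$, we may choose the coordinates so that $G(y,0)=y_1y_2$. Applying the Morse lemma again, we get
$$G(y,t)=y_1y_2+G'(y_3,\dots,y_6,t).$$
Near this point, $\cZ$ is contained in the smooth fivefold $\{x=0,\ y_1=y_2=0\}$, hence equal to it. So $\cZ$ is unique, and its general fiber is $\Sigma_t$. Finally, $G'=0$, and (\ref{morse}) shows that the tangent cone has rank 6.
\end{proof}

\section{The period map}

\subsection{The Andreotti--Mayer locus}
Let $N_4\subset\cA_{10}$ be the locus where the singular locus of the theta divisor has dimension at least 4.

\begin{theo}\label{AM}
The closure of the set of intermediate Jacobians of smooth prime Fano threefolds of degree $10$ is an irreducible component of $N_4$.
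\end{theo}

\begin{proof}
We follow the method of \cite{am}, working with a level structure. This closure is irreducible of dimension 20 (\cite{dim1}) and, by Theorem \ref{main}, is contained in a component $N$ of $N_4$. Choose a component $\cZ$ of the relative singular locus over $N$ that dominates $N$, with fibers of dimension at least 4. Differentiating the equation $\theta=0$ along $\cZ$ and using the heat equation, we see that for general $\tau\in N$, the Hessians of $\theta$ at the points of $\cZ_\tau$ are conormal to $N$.

Let $\tau$ tend to a general $J(X)$ along an arc of such points. The limit of $\cZ_\tau$ has dimension at least 4, hence contains $\Sigma$ by Theorem \ref{main}. By Theorem \ref{cones}, the Hessians at 35 suitable points of $\Sigma$ are independent, and the same then holds at nearby points of $\cZ_\tau$. Hence $\dim(N)\le55-35=20$.
\end{proof}

\subsection{Reconstructing the Lagrangian}
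We end with the consequence of the conjecture that was anticipated in \cite{dim2}.

\begin{coro}\label{tor}
For general $X$, the tangent cones to $\Theta$ along $\Sigma$ determine the unordered pair $\{A,A^\perp\}$ up to isomorphism.
\end{coro}

\begin{proof}
The projection from the identity of $V$ embeds the Segre variety of $\P(\End(V))$. By Theorem \ref{cones}, the variety of tangent cones is therefore $Y\times Y^\star$, polarized by $\cO(1,1)$.

Since $H^1(Y,\cO_Y)=0$, every line bundle on this variety is an exterior product. Any fibration of it onto a smooth projective surface is thus a product of fibrations of the factors. A regular surface of general type is not a product of curves, so the two projections are the only fibrations onto such surfaces. Up to exchanging the factors, we recover $\cO(1,0)$ and $\cO(0,1)$, hence $V$ and the bilinear map $\mu$.

It remains to note that $Y_A$, which determines $A$, is the set of $v$ for which the forms $\mu(v,\psi)$, $\psi\in V^\vee$, have a nonzero common kernel. Indeed, this kernel contains $K_v$. If $K_v=0$, any $\xi$ in it satisfies $v\wedge i_\psi\xi=0$ for all $\psi$, so that $\xi\in\Lambda_v$ and $\xi=0$.
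\end{proof}

\section{Appendix: explicit computations}

We fix a basis $(x,y,z)$ of $E$, with dual basis $(p,r,q)$.

\subsection{Proof of Lemma \ref{A0}}\label{app1}
Set $[l,l']=l^2\wedge ll'\wedge l'^2$, so that $p^3=[y,z]$, $r^3=[z,x]$, and $q^3=[x,y]$. The spaces $A_0\cap\Lambda_{x^2}$ and $A_0\cap\Lambda_{pq}$ are stable under the diagonal torus, hence are spanned by monomials in $p,r,q$.

a) The first space contains $\Sym^3\langle r,q\rangle$. If it were larger, it would contain $pr^2$, by invariance under the stabilizer of $x$. But $pr^2$ is proportional to the derivative at $\eps=0$ of $[z,x-\eps y]$, which is
$$-z^2\wedge yz\wedge x^2-2z^2\wedge xz\wedge xy\notin\Lambda_{x^2}.$$
The derivative of $\Lambda_v$ in the direction $v'$ is, up to sign, the form $(v\wedge w,v\wedge w')\mapsto v'\wedge v\wedge w\wedge w'$. On the normal space, it induces an $\SL_2$-equivariant map
$$\Sym^2(E/x)\to\Sym^2(\Sym^3(E/x))\isom\Sym^6(E/x)\oplus\Sym^2(E/x).$$
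This map is nonzero, as one sees by evaluating at $v'=yz$ on the pair $(r^3,q^3)$. It is therefore an isomorphism onto the second summand.

b) The second space contains $p^3$ and $q^3$. If it were larger, it would contain $p^2q$ and $pq^2$, by invariance under the stabilizer of $pq$. It would then contain $(p+q)^3=\pm[y,x-z]$, which is impossible because $pq$ does not vanish on $(x-z)^2$. The derivative of $\Lambda_\phi$ in the normal direction $r^2$ is the form $(\xi,\xi')\mapsto i_{r^2}\xi\wedge\xi'\in\wedge^5\ker(pq)$. It vanishes on $(p^3,p^3)$ and $(q^3,q^3)$, but not on $(p^3,q^3)$.\qed

\subsection{Proof of Lemma \ref{cup}}\label{app2}
Set $P=2H+q-p$. Let $E_p=\langle y,z\rangle$ and $E_q=\langle x,y\rangle$, and let $V_p$ and $V_q$ be the spaces of conics through $p$ and through $q$. Riemann--Roch and Serre duality give
$$H^0(P)=V_p,\quad H^1(P)=E_q^\vee,\quad H^0(P-H)=E_p,\quad H^1(P-H)=V_q^\vee.$$
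An element $\xi$ of $T=(\Sym^3E)^\vee$ maps a conic $w\in V_p$ to the linear form $k\mapsto\xi(kw)$ on $E_q$. We use the basis
$$a=xy,\quad b=xz,\quad c=y^2,\quad d=yz,\quad e=z^2$$
of $V_p$, omit the wedge signs between these letters, and set $\xi_{ijk}=\xi(x^iy^jz^k)$. The matrix of the cup product on $H^0(P)$ is
\begin{equation}\label{rows}
\begin{pmatrix}\xi_x\\\xi_y\end{pmatrix}=
\begin{pmatrix}\xi_{210}&\xi_{201}&\xi_{120}&\xi_{111}&\xi_{102}\\
\xi_{120}&\xi_{111}&\xi_{030}&\xi_{021}&\xi_{012}\end{pmatrix}.
\end{equation}
It has rank 2 for general $\xi$. Transposing and exchanging $p$ and $q$, we get the same result for $P-H$.

By the K\"unneth formula, the cohomology sequence of (\ref{seq}) is
\begin{multline*}
0\to\Sym^3E_p\to\wedge^3V_p\to H^0(S_0,L)\\
\to\Sym^2E_p\otimes V_q^\vee\stackrel{\rho}{\to}\wedge^2V_p\otimes E_q^\vee\to H^1(S_0,L).
\end{multline*}
The first map and $\rho$ are given by multiplication by $x\wedge y\wedge z$. The former sends $l^3$ to $lx\wedge ly\wedge lz$, and the value of $\rho(l^2\otimes\lambda)$ on $k\in E_q$ is
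$$\lambda(kx)\,ly\wedge lz-\lambda(ky)\,lx\wedge lz+\lambda(kz)\,lx\wedge ly.$$
For $l=sy+tz$, we have
\begin{align*}
ly\wedge lz&=s^2\,cd+st\,ce+t^2\,de,\\
lx\wedge lz&=s^2\,ad+st\,(ae+bd)+t^2\,be,\\
lx\wedge ly&=s^2\,ac+st\,(ad+bc)+t^2\,bd.
\end{align*}
The nine coefficients are independent in $\wedge^2V_p$, and $E_q\cdot E=V_q$. Hence $\rho$ is injective, and $H^0(S_0,L)$ is the quotient of $\wedge^3V_p$ by the span of $acd$, $ace+bcd$, $ade+bce$, and $bde$. It has the basis
$$abc,\quad abd,\quad abe,\quad ade,\quad cde,\quad\sigma_0=ace.$$
This proves a).

Write an element of $\wedge^2V_p\otimes E_q^\vee$ as the pair $(\omega_x,\omega_y)$ of its values on $x$ and $y$, and denote coefficients by superscripts. The formulas above show that the four linear forms
$$\omega_x^{ab},\qquad\omega_y^{ab},\qquad\omega_y^{cd}+\omega_x^{ad}-\omega_x^{bc},\qquad\omega_y^{ce}+\omega_x^{ae}$$
vanish on the image of $\rho$. They are therefore defined on its cokernel, which is a subspace of $H^1(S_0,L)$. The cup product with $\xi$ maps $H^0(S_0,L)$ into this subspace, by contraction with the two rows of (\ref{rows}). Composed with our four forms, it has the matrix
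$$\begin{pmatrix}
\xi_{120}&\xi_{111}&\xi_{102}&0&0&0\\
\xi_{030}&\xi_{021}&\xi_{012}&0&0&0\\
-\xi_{210}&-\xi_{201}&0&\xi_{102}&\xi_{012}&0\\
0&0&-\xi_{201}&-\xi_{111}&-\xi_{021}&0
\end{pmatrix}.$$
For general $\xi$, this matrix has rank 4, which proves b).

Finally, consider a vector of linear forms in $\xi$ which is killed by this matrix. The upper left $2\times3$ block has independent indeterminate entries, so its kernel is generated by the vector of its minors, which has degree 2. The first three coordinates of our vector are therefore zero. The last two rows then force the next two coordinates to vanish. This proves c).\qed

\end{document}
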